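\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{cond}[thm]{Condition}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\bP{{\mathbb P}}\def\bG{{\mathbb G}}\def\bL{{\mathbb L}}\def\bT{{\mathbb T}}
\def\M{{\mathcal M}}\def\cH{{\mathcal H}}\def\cU{{\mathcal U}}\def\cI{{\mathcal I}}
\def\cS{{\mathcal S}}\def\cE{{\mathcal E}}\def\cN{{\mathcal N}}\def\cO{{\mathcal O}}
\def\bM{{\mathbf M}}\def\bN{{\mathbf N}}\def\bR{{\mathbf R}}\def\bH{{\mathbf H}}\def\bD{{\mathbf D}}
\def\g{{\mathfrak g}}\def\sP{{\mathsf P}}\def\sK{{\mathsf K}}\def\sfs{{\mathsf s}}
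\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}\def\om{\omega}\def\si{\sigma}
\def\Ga{\Gamma}\def\La{\Lambda}\def\Si{\Sigma}\def\Th{\Theta}\def\De{\Delta}
\def\pl{{\rm pl}}\def\sst{{\rm ss}}\def\inv{{\rm inv}}\def\virt{{\rm virt}}\def\mov{{\rm mov}}
\def\op{\oplus}\def\ot{\otimes}\def\bt{\boxtimes}\def\ra{\rightarrow}\def\sm{\setminus}
\def\an#1{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{Enumerative invariants and wall-crossing formulae\\ in abelian categories of dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Joyce's enumerative invariants of abelian categories, and their wall-crossing formula, require quasi-smooth moduli stacks. For sheaves on a 3-fold $X$ this is a Fano type condition, and it always fails for sheaves of dimension zero. We extend the theory to moduli stacks with cotangent complex perfect in $[-2,1]$, and apply it to sheaves of every dimension on every smooth projective 3-fold. The invariants count Higgs sheaves $E\ra E\ot K_X$, and lie in a new Lie algebra of relative homology classes.

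If $-K_X$ is nef, Higgs semistability is ordinary semistability and the Lie algebra is explicit. Our invariants then specialize to Joyce's for Fano 3-folds, and to the Joyce--Song invariants for Calabi--Yau 3-folds. We also give a 3-fold on which Joyce's theorem is false if the Higgs fields are left out.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{s1}

Let $X$ be a connected smooth projective 3-fold over $\C$. Write $\M_\al$ for the moduli stack of pure sheaves on $X$ with numerical class $\al$, and $\M_\al^\pl$ for its rigidification by scalars. Joyce \cite{Joyc2} puts a Lie bracket on $\bigoplus_\al H_{2-2\chi(\al,\al)}(\M_\al^\pl)$. His main results \cite[Th.s 5.7--5.9]{Joyc2} give classes $[\M_\al^\sst(\tau)]_\inv$ in this Lie algebra, which extend Behrend--Fantechi virtual classes \cite{BeFa} to moduli stacks with strictly semistable points, and obey a universal wall-crossing formula.

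These results hold in general abelian categories, provided the semistable stacks are {\it quasi-smooth\/} \cite[Ass.s 5.1(f), 5.2(e)]{Joyc2}. On $X$ this says that $\Ext^3(E,E)=0$. It is true for semistable sheaves of positive dimension on a Fano 3-fold, which is the setting of \cite[Th.~7.69]{Joyc2}. It is false whenever $E\cong E\ot K_X$, for instance if $E$ is a skyscraper sheaf or the structure sheaf of a flopping curve. The following is left open in \cite[\S 7.8.1(A),(C)]{Joyc2}.

\begin{quest}
\label{q1}
{\bf(a)} Does the theory extend to $3$-folds which are not Fano?

\noindent{\bf(b)} Can it include sheaves of dimension zero?
\end{quest}

We answer both by extending Joyce's theorems to moduli stacks with one further obstruction space. The abstract statements are Theorems \ref{main1} and \ref{main2}. Section \ref{s2} constructs virtual classes, \S\ref{s3} defines the Lie algebra, \S\ref{s4} states the main results, and \S\ref{s5} applies them to 3-folds. The proofs of Theorems \ref{main1}--\ref{main2} and the comparison with Joyce--Song are postponed to \S\ref{s6} and~\S\ref{s7}.

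\subsection{Summary of the results for 3-folds}
\label{s11}

A {\it Higgs sheaf\/} is a pair $(E,\phi)$ with $\phi\in\Hom(E,E\ot K_X)=\Ext^3(E,E)^*$. Its stability is tested on $\phi$-invariant subsheaves. Let $\cH_\al$ be the stack of pure Higgs sheaves of class $\al$. Moduli spaces of stable Higgs sheaves have virtual classes, but they are not compact, and the difficulty is to decide where these classes should live. Homology relative to the locus of large $\phi$ forgets too much. On a Calabi--Yau 3-fold, for example, the line of scalar Higgs fields on $E\op F$ can be moved off to infinity by pulling the two eigenvalues apart.

We let $\phi$ become large only if the absolute values of its eigenvalues have no large gap. This gives a relative homology group $\g_\al$ in degree $2-2\chi(\al,\al)$, and $\g=\bigoplus_\al\g_\al$ is a Lie algebra (Definition \ref{defg} and Theorem \ref{lie}). Fix $d\in\{0,1,2,3\}$, and consider classes of pure $d$-dimensional sheaves. Below, $\tilde U$ are the combinatorial coefficients of \cite[\S 3.2]{Joyc2}.

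\begin{thm}
\label{thmA}
Let\/ $X$ be any connected smooth projective $3$-fold. For each\/ $\al,$ and each\/ $\tau$ which is Gieseker or $\mu$-stability for a real ample class, there is a canonical class $[\cH_\al^\sst(\tau)]_\inv\in\g_\al$. These satisfy:
\begin{itemize}
\item[{\bf(a)}] If all\/ $\tau$-semistable Higgs sheaves of class $\al$ are stable, then $[\cH_\al^\sst(\tau)]_\inv$ is the virtual class of their moduli space.
\item[{\bf(b)}] Given $\al$ and a real ample class $\om,$ let\/ $\Ga$ be the finite set of classes of nonzero summands of\/ $\mu^\om$-semistable Higgs sheaves of class $\al$. If\/ $\tau,\tilde\tau$ come from real ample classes sufficiently close to $\om,$ then
\begin{equation}
\begin{split}
[\cH_\al^\sst(\tilde\tau)]_\inv=\sum_{\substack{\al_1,\ldots,\al_n\in\Ga\\ \al_1+\cdots+\al_n=\al}}&\tilde U(\al_1,\ldots,\al_n;\tau,\tilde\tau)\cdot{}\\[-8pt]
&\bigl[\bigl[\cdots\bigl[[\cH_{\al_1}^\sst(\tau)]_\inv,[\cH_{\al_2}^\sst(\tau)]_\inv\bigr],\ldots\bigr],[\cH_{\al_n}^\sst(\tau)]_\inv\bigr].
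\end{split}
\label{wcf}
\end{equation}
\end{itemize}
\end{thm}

Let $\cI_\al\subseteq\cH_\al$ be the open substack where $\phi$ is an isomorphism. As $\cH_\al$ retracts onto $\M_\al$, we write $H_*(\M_\al^\pl,\cI_\al^\pl)$ for $H_*(\cH_\al^\pl,\cI_\al^\pl)$. A point $(E,\phi)\in\cI_\al$ gives a {\it disc class\/} $\an{E,\phi}\in H_2(\M_\al^\pl,\cI_\al^\pl)$, represented by $\{(E,t\phi):|t|\le 1\}$.

\begin{thm}
\label{thmB}
Suppose that\/ $-K_X$ is nef, or that\/ $d=0$. Then:
\begin{itemize}
\item[{\bf(a)}] $(E,\phi)$ is $\tau$-semistable if and only if\/ $E$ is. We therefore write $[\M_\al^\sst(\tau)]_\inv$ for the invariants of Theorem\/ {\rm\ref{thmA}}.
\item[{\bf(b)}] $\g_\al=H_{2-2\chi(\al,\al)}(\M_\al^\pl,\cI_\al^\pl)$. This is Joyce's group if\/ $\al\cdot[K_X]\ne\al$.
\item[{\bf(c)}] The invariants lie in the Lie subalgebra spanned by $H_*(\M^\pl)$ and the disc classes. Its bracket is Joyce's on $H_*(\M^\pl),$ and is otherwise given by the explicit formulae \eqref{br2}--\eqref{br3}.
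\item[{\bf(d)}] If\/ $X$ is Fano, $d>0$ and\/ $\tau$ is Gieseker stability, the invariants agree with those of\/ {\rm\cite[Th.~7.69]{Joyc2}} whenever the latter are defined.
\item[{\bf(e)}] If\/ $K_X\cong\cO_X,$ $H^1(\cO_X)=0$ and\/ $\tau$ is Gieseker stability for an ample line bundle, then $[\M_\al^\sst(\tau)]_\inv$ is a combination of disc classes with total coefficient\/ $-\overline{DT}{}^\al(\tau),$ where $\overline{DT}{}^\al(\tau)$ is the invariant of Joyce--Song\/ {\rm\cite{JoSo}}.
\end{itemize}
\end{thm}

Thus for weak Fano 3-folds, say, there is one wall-crossing formula in which sheaves of Fano type and of Calabi--Yau type interact. One might hope for a statement on all 3-folds with no Higgs fields. This is not possible.

\begin{thm}
\label{thmC}
There is a smooth projective rational\/ $3$-fold on which no classes $[\M_\al^\sst(\tau)]_\inv\in H_*(\M_\al^\pl),$ for $\rk\al\in\{1,2\},$ have all three of the following properties: they equal the virtual classes in rank one; they depend only on the substack\/ $\M_\al^\sst(\tau)$ of semistable sheaves; and they satisfy Joyce's wall-crossing formula for nearby polarizations.
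\end{thm}

\subsection{Relation to other work}
\label{s12}

Karpov--Moreira \cite{KaMo} prove a K-theoretic wall-crossing formula without framing functors, and Anderson--Joyce \cite{AnJo} apply \cite{Joyc2} to superpositive curve classes on any 3-fold. Both need quasi-smoothness. Kuhn--Liu--Thimm \cite{KLT} treat equivariant 3-Calabi--Yau categories using symmetric obstruction theories, so for them $K_X$ is trivial up to a character.

Higgs sheaves are sheaves on the Calabi--Yau 4-fold $K_X$, so the closest work is the 4-Calabi--Yau wall-crossing of Bojko \cite{Bojk} and Bojko--Kuhn--Liu--Thimm \cite{BKLT}. There the moduli spaces, or their fixed loci under a torus preserving the Calabi--Yau structure, must be proper. Ours are not proper, and rescaling $\phi$ does not preserve the volume form. The new ingredients which deal with this are the groups $\g_\al$, the localized Euler classes of \S\ref{s61}, and the residue formula of~\S\ref{s24}.

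The reduction to simple walls by means of complete flags is due to Mochizuki \cite{Moch} and Joyce \cite{Joyc2}, and master spaces to Thaddeus \cite{Thad}. We organize the reduction by slope-ordered products and their logarithms, as in \cite{Joyc1,KaMo,KoSo}. We do not treat the reduced or equivariant versions of \cite{Joyc2}.

\section{Virtual classes without quasi-smoothness}
\label{s2}

\subsection{Localized characteristic classes}
\label{s21}

We use rational coefficients and the analytic topology. On a quotient stack $[R/G]$ with $G$ reductive, (co)homology is computed equivariantly for a maximal compact subgroup $G_c$, so Hermitian metrics are available. On arbitrary closed subsets we use sheaf cohomology and Borel--Moore homology.

If $\sfs$ is a continuous section of an oriented vector bundle $O$, write $e(O;\sfs)$ for the pullback of the Thom class. It is supported on $\sfs^{-1}(0)$. If $\Th$ is a bounded complex of complex vector bundles which is exact over an open set $U$, its Chern character lies in $H^*(-,U)$. Put
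\begin{equation*}
e_z(\Th)=\sum_{i\ge0}z^{\rk\Th-i}c_i(\Th)=z^{\rk\Th}\exp\Bigl(\sum_{i\ge1}(-1)^{i-1}(i-1)!\ch_i(\Th)z^{-i}\Bigr).
\end{equation*}
Set $\bar e_z(\Th)=e_z(\Th)-1$ if $\rk\Th=0$, and $\bar e_z(\Th)=e_z(\Th)$ otherwise. In the second case $U$ is empty, so $\bar e_z(\Th)$ always has coefficients in $H^*(-,U)$.

\subsection{Higgs stacks and their virtual classes}
\label{s22}

In \S\ref{s22}--\S\ref{s23}, let $\bN=[\bR/G]$, where $G$ is reductive and $\bR$ is a finitely presented derived scheme whose classical truncation $R$ is quasi-affine. Suppose $\bL_\bN$ is perfect in $[-2,1]$, and put $\cN=[R/G]$.

\begin{dfn}
\label{defvirt}
The {\it Higgs stack\/} $\cH(\bN)=[\hat R/G]$ is the classical truncation of $T^*[-2]\bN$. Choose a {\it resolution}, that is, a complex of vector bundles
\begin{equation*}
E_{-1}\longrightarrow E_0\longrightarrow E_1\stackrel{q}{\longrightarrow}E_2
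\end{equation*}
on $\cN$ representing $\bT_\bN|_\cN$. Then $\cH(\bN)=\{\xi\in E_2^*:\xi\circ q=0\}$. The intrinsic normal cone \cite{ArPs,BeFa} gives a closed cone $C\subseteq\ker q\subseteq E_1$ of pure dimension $\rk E_0-\rk E_{-1}$. Denote by a bar the antilinear isomorphism $E_1^*\ra E_1$ given by a Hermitian metric. For $(c,\xi)\in C\times_\cN E_2^*$ the vectors $c$ and $\overline{\xi\circ q}$ are orthogonal, so their sum vanishes exactly on $\cH(\bN)$. Define
\begin{equation}
[\cH(\bN)]_\virt=(-1)^{\rk E_2}\,[C\times_\cN E_2^*]\cap e\bigl(E_1;c+\overline{\xi\circ q}\bigr)\in H^{\rm BM}_{2\rk\bL_\bN}(\cH(\bN)).
\label{virt}
\end{equation}
If $P\ra\cH(\bN)$ is smooth, $[P]_\virt$ means the pullback of this class.
\end{dfn}

This is a topological form of Kiem--Li's construction \cite{KiLi} for the cosection $\xi\circ q$. It plays the part of the 4-Calabi--Yau class \cite{BoJo,OhTh} of $T^*[-2]\bN$, though we need no comparison with that class. The sign amounts to orienting the fibres of $E_2^*$ by their conjugate complex structure.

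\begin{lem}
\label{lemvirt}
The class \eqref{virt} is independent of choices, is compatible with products, and is the Behrend--Fantechi class if\/ $\bN$ is quasi-smooth. It has an equivariant lift for the action of\/ $S^1$ which rotates $\xi$.
\end{lem}

\begin{proof}
Metrics form a convex set. Any two resolutions embed in a third by quasi-isomorphisms which are termwise inclusions of subbundles, so consider $E_\bullet\subseteq E'_\bullet$ with exact quotient $K_\bullet$. Topologically $E'_\bullet=E_\bullet\op K_\bullet$ and $K_1=K'\op K''$, where $K'$ is the image of $K_0$ and $K''\cong K_2$. Then $C'=C\times_\cN K'$. The section for $E'_\bullet$ is the sum of the section for $E_\bullet$, the identity of $K'$, and an antilinear isomorphism $K_2^*\ra K''$. The last has degree $(-1)^{\rk K_2}$, which proves independence. For the next two claims use a product resolution, or one with $E_2=0$. For the last, let $S^1$ act with weight $1$ on $E_2^*$ and weight $-1$ on $C\subseteq E_1$.
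\end{proof}

\subsection{Global charts}
\label{s23}

\begin{prop}
\label{chart}
There are $G$-representations $V_0,V_1,V_2,$ an invariant open $V\subseteq V_0,$ equivariant regular maps $s:V\ra V_1$ and\/ $q:V\ra\Hom(V_1,V_2)$ with\/ $q(x)s(x)=0$ and\/ $R=s^{-1}(0),$ and a subbundle $E_2\subseteq R\times V_2,$ such that:
\begin{itemize}
\item[{\bf(a)}] $\Lie G\ra V_0\ra V_1\ra E_2$ is a resolution, whose cone is the normal cone $C_{R/V}$.
\item[{\bf(b)}] Define $\si:V\times V_2^*\ra V_1^*$ by $\si(x,\xi)=\xi\circ q(x)$. On $\{s=\si=0\},$ which is an affine bundle over $\hat R,$ the tangent complex of\/ $T^*[-2]\bN$ is the self-dual complex in degrees $[-1,3]$
\begin{equation}
\Lie G\longrightarrow V_0\op E_2^*\xrightarrow{({\rm d}s,{\rm d}\si)}V_1\op V_1^*\longrightarrow V_0^*\op E_2\longrightarrow(\Lie G)^*.
\label{five}
\end{equation}
\item[{\bf(c)}] Let\/ $\hat V\subseteq V\times V_2^*$ be the total space of a smooth\/ $G_c$-invariant complex subbundle over a neighbourhood of\/ $R,$ which maps isomorphically to $E_2^*$ over $R$. Then $s+\bar\si$ has zero set\/ $\hat R$ in $\hat V,$ and
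\begin{equation*}
[\cH(\bN)]_\virt=(-1)^{\rk E_2}[\hat V]\cap e(V_1;s+\bar\si).
\end{equation*}
\end{itemize}
\end{prop}

\begin{proof}
If $f\in\cO(R)$ and $R_f$ is affine, then the higher cohomology of any quasi-coherent sheaf on $R$ is $f$-power torsion. The obstructions to lifting functions up the Postnikov tower of $\bR$ are derivations with values in such groups, and only finitely many of the groups are nonzero. So for each $g\in\cO(R)$, the function $f^ng$ lifts to $\bR$ when $n\gg0$. As $G$ is reductive, we obtain an equivariant map $\bR\ra V_0$ which is a closed immersion into an invariant open set $V$.

On the quasi-affine scheme $V$, local cycles of a complex become global after multiplication by functions vanishing outside $V$. So we can kill the first two homotopy sheaves of the fibre of $\cO_V\ra\cO_\bR$ by adjoining free generators $V_1^*,V_2^*$ in degrees $-1,-2$. Their differentials define $s$ and $q$. This gives a dg-manifold $\bD$ and an equivariant map $\bR\ra\bD$, which is an isomorphism on classical truncations and has $\bL_{\bR/\bD}$ in degrees $\le-3$. By the hypothesis on $\bL_\bN$, we have $\bL_{\bR/\bD}|_R=K[3]$ for a subbundle $K\subseteq R\times V_2^*$. Taking $E_2$ to be the annihilator of $K$ proves (a).

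The dg-manifold $T^*[-2]\bD$ has base $V\times V_2^*$, and its generators in degree $-1$ have differential $(s,\si)$. So the tangent complex of $T^*[-2][\bD/G]$ is \eqref{five} with $V_2$ in place of $E_2$. In the correspondence
\begin{equation*}
T^*[-2][\bD/G]\longleftarrow T^*[-2][\bD/G]\times_{[\bD/G]}\bN\longrightarrow T^*[-2]\bN,
\end{equation*}
the left map has cotangent complex $K[3]$ and the right map is a $K$-torsor. They replace $V_2$ by $E_2$ and $V_2^*$ by $E_2^*$ respectively, giving (b).

For (c), the graphs of $t^{-1}s$ degenerate to $C_{R/V}$ as $t\ra0$, and the whole family lies in $\{(x,c)\in V\times V_1:q(x)c=0\}$. After pulling it back to $\hat V$, the section $c+\bar\si$ has zero set $\hat R$ for every $t$. Now compare $t=1$ with $t=0$.
\end{proof}

\subsection{A residue formula with noncompact fixed loci}
\label{s24}

Let $S^1$ act on a manifold $A$ and on a real vector bundle $O\ra A$, with $TA-O$ oriented. Let $\sfs$ be a smooth equivariant section, $B=\sfs^{-1}(0)$ and $Z=B^{S^1}$. Along $A^{S^1}$, write the normal bundle as $N=\bigoplus_{k\ge1}N_k$, and $O=O_0\op\bigoplus_{k\ge1}O_k$. Here $N_k,O_k$ carry the complex structures for which $S^1$ has weight $k$. These orient $TA^{S^1}-O_0$, so we have a class $[Z]=[A^{S^1}]\cap e(O_0;\sfs)\in H_*^{\rm BM}(Z)$. The normal derivative of $\sfs$ consists of complex linear maps $D_k:N_k\ra O_k$, which we regard as complexes in degrees $[-1,0]$.

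\begin{prop}
\label{residue}
Suppose $S^1$ acts freely on $B\sm Z,$ and\/ $D_k$ is invertible along $Z$ for $k\ge2$. Let\/ $U\subseteq Z$ be an open set on which\/ $D_1$ is invertible. Then $B\sm U$ is closed, and every compactly supported equivariant cohomology class $\eta$ on $B\sm U$ satisfies
\begin{equation*}
\Res_z\int_{[Z]\cap\bar e_z(D_1)}\eta=0,
\end{equation*}
where $z$ is the equivariant parameter and\/ $[Z]\cap\bar e_z(D_1)$ is taken in $H_*^{\rm BM}(Z\sm U)$.
\end{prop}

\begin{proof}
We adapt the boundary argument of Kalkman \cite{Kalk}. Let $\hat A$ be the real oriented blow-up of $A$ along $A^{S^1}$. Its boundary is the sphere bundle $S(N)$. Extend the splitting of $O$ over a tubular neighbourhood, and divide the components of $\sfs$ in the $O_k$, $k\ge1$, by an invariant function which is the radius near $A^{S^1}$, is positive elsewhere, and is $1$ outside the tube. This gives a continuous section over $\hat A$, with boundary value $(x,v)\mapsto(\sfs(x),D_xv)$. Its zero set $\hat B$ is proper over $A$, with image between $B\sm Z$ and $B\sm U$. Hence $B\sm U$ is closed.

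The action is free near $\hat B$, and $\eta$ gives a compactly supported class on $\hat B/S^1$. By Stokes' theorem, its pairing with the Euler class of the section over $S(N)/S^1$ is zero. The maps $D_k$ for $k\ge2$ cut out $\pi:\bP(N_1)\ra A^{S^1}$ transversely. It remains to show that
\begin{equation*}
\pi_*\bigl(e(O_1(1);D_1)\,c_1(\cO(1))^j\bigr)=\Res_z z^j\,\bar e_z(D_1)\quad\text{in $H^*(Z,U)$.}
\end{equation*}
In absolute cohomology this is the projective bundle formula, which is enough unless $N_1,O_1$ have the same rank $n$. In that case both sides are pulled back from the ${\rm U}(n)^2$-equivariant cohomology of $({\rm Mat}_n(\C),{\rm GL}_n(\C))$. This injects into $H^*(B{\rm U}(n)^2)$, because the latter surjects onto $H^*(B{\rm U}(n))$.
\end{proof}

\section{Lie algebras on relative homology of moduli stacks}
\label{s3}

\subsection{Assumptions and notation}
\label{s31}

\begin{ass}
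\label{ass1}
{\bf(Moduli stacks.)} Let $\sK$ be a lattice of finite rank.

\noindent{\bf(a)} $\M=\coprod_{0\ne\al\in\sK}\M_\al$ is an open substack, closed under direct sums and nonzero summands, of the moduli stack of a $\C$-linear abelian category of compact type \cite[Def.~3.26]{Joyc2}. It has the data of \cite[Ass.s 4.4, 5.1(d)]{Joyc2}. That is, there are locally finitely presented derived enhancements $\bM_\al,\bM_\al^\pl$, to which direct sum $\Phi$ and the action $\Psi$ of $[*/\bG_m]$ lift. There are also biadditive perfect complexes $\cE_{\al,\be}$ on $\M_\al\times\M_\be$, of rank $\chi(\al,\be)$ and weights $(1,-1)$, such that $\bL_{\bM_\al}|_{\M_\al}$ is the restriction of $\cE_{\al,\al}[-1]$ to the diagonal, compatibly with $\Phi$. For sheaves, $\cE_{\al,\be}$ has fibre $R\Hom(E,F)^\vee$.

\noindent{\bf(b)} $\bL_{\bM_\al}$ is perfect in $[-2,1]$.

\noindent{\bf(c)} A {\it framing\/} is a vector bundle $F$ of weight one on an open substack of $\bM$ closed under summands, which is additive under $\Phi$, and whose rank is positive and given by a linear function on $\sK$. We require that each finite type open $\cN\subseteq\M$ lies in the domain of framings $F_1,\ldots,F_l$ whose ranks $n_1,\ldots,n_l$ span $\Hom(\sK,\Q)$, and whose joint frame bundle over $\cN$ is a quasi-affine scheme.
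\end{ass}

Put $\bH_\al=T^*[-2]\bM_\al$, with classical truncation $\cH_\al$. By (c), \S\ref{s22} applies to finite type open substacks of $\bM^\pl_\al$, with $G=\prod_k{\rm GL}_{n_k(\al)}/\bG_m$ and Higgs stack open in $\cH_\al^\pl$. We write points of $\cH_\al$ as $(E,\phi)$, or just $E$. For the $\bG_m$ which scales the first summand, the weight zero part of $\Phi^*\bL_{\bM_{\al+\be}}$ is $\bL_{\bM_\al\times\bM_\be}$. This gives direct sum maps $\Phi:\bH_\al\times\bH_\be\ra\bH_{\al+\be}$ with the same property.

\begin{ass}
\label{ass2}
{\bf(Spectra.)} With this direct sum, $\cH=\coprod_\al\cH_\al$ is also open in the moduli stack of an abelian category of compact type, and closed under nonzero summands. Each $E\in\cH$ has a nonempty compact {\it spectrum\/} $\Si(E)\subset[0,\infty)$, varying continuously in the Hausdorff metric, such that:

\noindent{\bf(a)} $\Si(E\op F)=\Si(E)\cup\Si(F)$ and $\Si(E,t\phi)=|t|\,\Si(E,\phi)$.

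\noindent{\bf(b)} For $t>0$, an analytic family of objects with $t\notin\Si$ splits functorially into a family with spectra in $[0,t)$ and one with spectra in $(t,\infty)$, either possibly zero. We write $p_t$ for the projection onto the second.

\noindent{\bf(c)} Let $\cI_\al\subseteq\cH_\al$ be the locus where $0\notin\Si$. If $\cI_\al\ne\emptyset$, then $\chi(\al,\be)+\chi(\be,\al)=0$ for all $\be$.
\end{ass}

Put $\|E\|=\max\Si(E)$. Call $E,F$ {\it separated\/} if the spectrum of one lies entirely below the spectrum of the other. If $\bM$ is quasi-smooth then $\cH=\M$, and Assumption \ref{ass2} holds with $\Si=\{0\}$.

Let $\Th_{\al,\be}$ be the weight one part of $\Phi^*\bT_{\bH_{\al+\be}}[-1]$ on $\cH_\al\times\cH_\be$. The projection $\bH\ra\bM$ gives a distinguished triangle
\begin{equation}
\Th_{\al,\be}\longrightarrow\cE_{\be,\al}^\vee\stackrel{h}{\longrightarrow}\cE_{\al,\be}[-3]\longrightarrow\Th_{\al,\be}[1],
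\label{tri}
\end{equation}
where $h$ is homogeneous of degree one in the Higgs fields.

\begin{lem}
\label{theta}
The $\Th_{\al,\be}$ are biadditive, $\Th_{\be,\al}\cong\Th_{\al,\be}^\vee[-4],$ and\/ $\Th_{\al,\be}$ is exact at separated pairs.
\end{lem}

\begin{proof}
On a triple sum, the nonzero weights of $\bT_\bH$ under $\bG_m^3$ are $e_i-e_j$. The part of weight $e_1-e_3$ is fixed by the second $\bG_m$, so it is the pullback of $\Th_{\al_1,\al_3}[1]$, and likewise for the other weights. This gives biadditivity. The duality follows from $\bT_\bH\cong\bL_\bH[-2]$.

At a point of $\cH$, the groups $H^{-1}$ and $H^0$ of $\bT_\bH$ are the infinitesimal automorphisms and deformations. At a separated sum they have weight zero, by Assumption \ref{ass2}(b). So do $H^3$ and $H^2$, by duality. Thus the fibre of $\Th_{\al,\be}$ has cohomology in just one degree, and its rank is zero by Assumption \ref{ass2}(c).
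\end{proof}

\subsection{The Lie bracket}
\label{s32}

\begin{dfn}
\label{defg}
Let $N>1$. Say $E$ has an {\it $N$-gap\/} if, for some $t\ge1$, the set $\Si(E)$ misses $(t,Nt)$ and meets both $[0,t]$ and $[Nt,\infty)$. Let $\cU_\al\subseteq\cH_\al$ be the analytic open substack of objects with no $N$-gap. For $R>0$, let $\cU'_\al\subseteq\cU_\al$ be the locus where $\|E\|>R$. Define
\begin{equation*}
\g_\al=\varinjlim_{N\ra\infty}\;\varprojlim_{R\ra\infty}H_{2-2\chi(\al,\al)}(\cU_\al^\pl,\cU_\al^{\prime\pl}),\qquad \g=\bigoplus_\al\g_\al.
\end{equation*}
From now on we work with fixed $N,R$. Everything we do is compatible with changing them.

If $E,F\in\cU$ are not separated then $E\op F\in\cU$. So by Lemma \ref{theta} and excision, cap product with $\bar e_z(\Th_{\al,\be})$ maps relative homology of $\cU_\al\times\cU_\be$ to relative homology of the open part lying over $\cU_{\al+\be}$. Let $D$ be the translation operator on homology induced by $\Psi$, as in \cite[\S 4.2]{Joyc2}, and $D_i$ its action on the $i^{\rm th}$ factor of a product. For $u\in H_{\rm even}(\cU_\al,\cU'_\al)$ and $v\in H_{\rm even}(\cU_\be,\cU'_\be)$, set
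\begin{equation}
[u,v]=(-1)^{\chi(\al,\be)}\Res_z\Phi_*e^{zD_1}\bigl((u\bt v)\cap\bar e_z(\Th_{\al,\be})\bigr).
\label{br1}
\end{equation}
\end{dfn}

\begin{thm}
\label{lie}
Equation \eqref{br1} induces a Lie bracket on $\g$. The inclusions $\M_\al\subseteq\cU_\al$ induce a morphism from Joyce's Lie algebra to $\g$.
\end{thm}

\begin{proof}
The determinant of a framing has nonzero weight. So the Leray--Hirsch theorem on finite type opens gives $H_*(\cU^\pl,\cU^{\prime\pl})=H_*(\cU,\cU')/\mathop{\rm Im}D$.

Take classes $u_i$ of types $\al_i$, and put $k_{ij}=(-1)^{\chi(\al_i,\al_j)}\bar e_{z_i-z_j}(\Th_{\al_i,\al_j})$. Let $\epsilon_{ij}$ be $(-1)^{\chi(\al_i,\al_j)}$ if $\Th_{\al_i,\al_j}$ has rank zero, and $0$ otherwise. Both are symmetric in $i,j$, by Lemma \ref{theta}. For a polynomial $\kappa$ in the $k_{ij}$ which is supported over $\cU$, let $\{\kappa\}$ be the image of
\begin{equation*}
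\Phi_*e^{\sum_iz_iD_i}\bigl((u_1\bt u_2\bt\cdots)\cap\kappa\bigr)
\end{equation*}
in $H_*(\cU^\pl,\cU^{\prime\pl})$. In each homological degree this is a rational function of the differences $z_i-z_j$, with poles only on diagonals. As $\Th$ has weights $(1,-1)$, replacing $u_i$ by $Du_i$ differentiates it in $z_i$. Hence $[u_1,u_2]=\Res_{z_1=z_2}\{k_{12}\}$ is well defined modulo $D$, and is antisymmetric.

For three classes consider the symmetric expression
\begin{equation*}
\kappa=k_{12}\bigl(k_{13}k_{23}+\epsilon_{13}k_{23}+\epsilon_{23}k_{13}\bigr)+\epsilon_{12}k_{13}k_{23}.
\end{equation*}
It is supported where at most one pair is separated, and so over $\cU$. By biadditivity, the bracketed factor is the kernel of \eqref{br1} for $(\al_1+\al_2,\al_3)$, up to a constant which contributes no residue at $z_2=z_3$. The last term has no pole at $z_1=z_2$. Therefore $[[u_1,u_2],u_3]=\Res_{z_2=z_3}\Res_{z_1=z_2}\{\kappa\}$. The cyclic sum of these iterated residues is zero by the residue theorem, which is the Jacobi identity. Finally, by \eqref{tri}, on $\M_\al\times\M_\be$ equation \eqref{br1} is the residue of \cite[eq.~(4.10)]{Joyc2}.
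\end{proof}

\subsection{An explicit form of the Lie algebra}
\label{s33}

\begin{cond}
\label{cond}
For each $\al$ there is $m$ such that, for all $E\in\cH_\al$, the set $\Si(E)\sm\{0\}$ is covered by $m$ intervals of the form $[t,2t]$.
\end{cond}

\begin{prop}
\label{explicit}
Under Condition\/ {\rm\ref{cond}} we have $\g_\al=H_{2-2\chi(\al,\al)}(\cH_\al^\pl,\cI_\al^\pl)$. The classes from $\M^\pl$ and the disc classes span a Lie subalgebra $\g^0\subseteq\g$. If\/ $(E,\phi)\in\cI_\al,$ $(F,\psi)\in\cI_\be$ and\/ $v\in H_*(\M_\be),$ then
\begin{align}
\bigl[\an{E,\phi},v\bigr]&=(-1)^{\chi(\al,\be)}\sum_{i\ge0}(-1)^i\,\Phi_*D_1^i\bigl(([E]\bt v)\cap\ch_i(\cE_{\al,\be})\bigr),
\label{br2}\\
\bigl[\an{E,\phi},\an{F,\psi}\bigr]&=(-1)^{\chi(\al,\be)}\chi(\al,\be)\,\an{E\op F,\phi\op\psi}.
\label{br3}
\end{align}
\end{prop}

\begin{proof}
Both $\cU_\al$ and $\cH_\al$ retract onto $\M_\al$ by scaling. If $E\in\cU_\al$ and $\min\Si(E)\le1$, then $\|E\|\le(2N)^m$. So for $R>(2N)^m$, objects of $\cU'_\al$ have $\min\Si>1$, and $\cU'_\al$ is preserved by scaling up. Hence $\cU'_\al$ and $\cI_\al$ are homotopy equivalent to their open parts where $\min\Si>R$. On the second of these, consider the homotopy
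\begin{equation*}
\phi\longmapsto\phi\cdot\exp\Bigl(-u\int_{\log\min\Si}^{\log\max\Si}\rho\bigl({\rm dist}(x,\log\Si)\bigr)\,p_{e^x}\,{\rm d}x\Bigr),\qquad u\in[0,1].
\end{equation*}
Here $\rho:[0,\infty)\ra[0,1]$ is continuous, is $0$ near $0$, and is $1$ on $[\frac13\log N,\infty)$. The homotopy rescales the spectral summands, fixes $\min\Si$, enlarges no gap, and ends in $\cU_\al$. So $\cU'_\al\subseteq\cI_\al$ is a homotopy equivalence, proving the first claim.

For $N$ large, $\an{E,\phi}$ is represented by the line $\C\phi\subset\cU_\al$. On $\C\phi\times\M_\be$ the map $h$ in \eqref{tri} is $th_1$, where $t$ is the coordinate on $\C$, and $h_1$ is invertible by Lemma \ref{theta}. Thus $\ch(\Th_{\al,\be})=\zeta\ch(\cE_{\al,\be})$, where $\zeta$ is the Thom class of $0\in\C$. So $\bar e_z(\Th_{\al,\be})=\zeta\sum_i(-1)^ii!\ch_i(\cE_{\al,\be})z^{-i-1}$, which gives \eqref{br2}.

On $\C\phi\times\C\psi$ we have $h=t_1h_1+t_2h_2$ with $h_1,h_2$ invertible. So $\Th_{\al,\be}$ is supported on finitely many lines through $0$ other than the axes, and $c_1(\Th_{\al,\be})$ is a combination of these lines of total degree $\chi(\al,\be)$. Each line represents $\an{E\op F,\phi\op\psi}$. The class $c_2$ gives a 0-cycle on the lines, which can be moved out to infinity. This proves \eqref{br3}.
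\end{proof}

Equation \eqref{br2} is the residue of the operation \cite[eq.~(1.22)]{Joyc2} proposed for odd Calabi--Yau categories, and \eqref{br3} is the bracket of Joyce--Song \cite{JoSo}.

\section{The main results}
\label{s4}

Let Assumptions \ref{ass1} and \ref{ass2} hold.

\begin{dfn}
\label{deffam}
A {\it semistable family\/} $\cS$ consists of a finite set $\Ga\subset\sK$, and nonempty finite type open substacks $\cS_\al\subseteq\cH_\al$ for $\al\in\Ga$, invariant under rescaling $\phi$, such that:
\begin{itemize}
\item[(i)] If $E_1\op\cdots\op E_n$ has class in $\Ga$, it lies in $\cS$ if and only if each $E_i$ does.
\item[(ii)] $\cS_\al$ has a separated good moduli space, on which $\|\cdot\|$ is a proper function.
\end{itemize}
By a {\it subobject\/} of $E\in\cS$ we mean $0\ne E'\subsetneq E$ with $E',E/E'\in\cS$. A {\it slope function\/} is $\nu=\theta/r$, where $\theta,r:\sK\ra\R$ are linear and $r>0$ on $\Ga$. Write $\cS_\al(\nu)\subseteq\cS_\al$ for the objects having no subobject of larger slope.
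\end{dfn}

We will use relative Geometric Invariant Theory in the following form. Given a projective morphism $\mathcal Y\ra\cS_\al^\pl$ and a relatively ample $\Q$-line bundle, the points of $\mathcal Y$ satisfying the Hilbert--Mumford inequalities form an open substack, whose good moduli space is projective over that of $\cS_\al$. This is \cite{GHH} applied in the \'etale local quotient charts of \cite[Th.~4.12]{AHR}. The inequalities are indexed by filtrations by subobjects \cite[Prop.~3.32]{Joyc2}. Real coefficients are harmless, as only the signs of finitely many rational linear forms matter. Using the line bundles $\det F_k$, we see that the nonempty $\cS_\al(\nu)$ of any one slope again form a semistable family.

\begin{thm}
\label{main1}
For each semistable family $\cS$ and\/ $\al\in\Ga$ there is a class $[\cS_\al]_\inv\in\g_\al,$ depending only on $\cS_\al,$ such that:
\begin{itemize}
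\item[{\bf(i)}] If no object of\/ $\cS_\al$ is decomposable, then $[\cS_\al]_\inv=[\cS_\al^\pl]_\virt$.
\item[{\bf(ii)}] Let\/ $F$ be a framing of rank\/ $n_F$ defined on $\cS$. Let\/ $\pi:J_\al\ra\cS_\al^\pl$ parametrize $E$ with a line in $F(E)$ not contained in $F(E')$ for any subobject\/ $E'$. With the Euler class localized as in\/ {\rm\S\ref{s61},}
\begin{equation}
\begin{split}
&\pi_*\bigl([J_\al]_\virt\cap e(T_\pi;a)\bigr)\\
&\quad=\sum_{\substack{\al_1,\ldots,\al_n\in\Ga\\ \al_1+\cdots+\al_n=\al}}\frac{(-1)^{n+1}n_F(\al_1)}{n!}\bigl[\bigl[\cdots\bigl[[\cS_{\al_1}]_\inv,[\cS_{\al_2}]_\inv\bigr],\ldots\bigr],[\cS_{\al_n}]_\inv\bigr].
\end{split}
\label{pair}
\end{equation}
This determines the invariants uniquely.
\item[{\bf(iii)}] Under Condition\/ {\rm\ref{cond},} $[\cS_\al]_\inv$ lies in $\g^0$.
\end{itemize}
\end{thm}

The invariant of an empty stack is taken to be zero. In the enveloping algebra $U(\g)$, put
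\begin{equation*}
\de(\cS_\al)=\sum_{\al_1+\cdots+\al_n=\al,\ \al_i\in\Ga}\frac1{n!}\,[\cS_{\al_1}]_\inv\cdots[\cS_{\al_n}]_\inv.
\end{equation*}
For $\cS_\al(\nu)$ the sum is taken in its own family, so that all $\nu(\al_i)=\nu(\al)$.

\begin{thm}
\label{main2}
For every slope function $\nu$ and\/ $\al\in\Ga$ we have
\begin{equation}
\de(\cS_\al)=\sum_{\substack{\al_1+\cdots+\al_n=\al,\ \al_i\in\Ga\\ \nu(\al_1)>\cdots>\nu(\al_n)}}\de(\cS_{\al_1}(\nu))\cdots\de(\cS_{\al_n}(\nu)).
\label{hn}
\end{equation}
Hence the $[\cS_\al(\nu)]_\inv$ for any two slope functions are related by the wall-crossing formula \eqref{wcf}.
\end{thm}

\begin{rem}
\label{formal}
{\bf(a)} The last sentence is formal. By the definition \cite[eq.~(3.3)]{Joyc2} of the coefficients $U$, equation \eqref{hn} is the wall-crossing formula from $\nu$ to the constant slope function. Such formulae can be inverted and composed by \cite[Th.~3.11]{Joyc2}, and written with Lie brackets by \cite[Th.~3.12]{Joyc2}.

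\noindent{\bf(b)} If $\bM$ is quasi-smooth along $\cS$ then \eqref{pair} is \cite[eq.~(5.30)]{Joyc2}, so we recover Joyce's invariants. Definition \ref{deffam}(ii) takes the place of his properness hypotheses \cite[Ass.~5.2(g),(h)]{Joyc2}. It can fail for weak stability conditions such as $\mu$-stability, which we treat in \S\ref{s52} by refining them.
\end{rem}

\section{Applications to coherent sheaves on 3-folds}
\label{s5}

\subsection{Verifying Assumptions \ref{ass1} and \ref{ass2}}
\label{s51}

Let $\sK$ be the numerical Grothendieck group of $X$, and $\M$ the stack of pure $d$-dimensional sheaves. Assumption \ref{ass1}(a),(b) are checked in \cite[\S 7.2]{Joyc2}. For (c) take $F_k(E)=H^0(E\ot B_k)$, for sufficiently positive vector bundles $B_k$ whose classes span $\sK\ot\Q$, including $\cO_X(n)$ and $\cO_X(n')$ with $n'\gg n\gg0$. The frame bundle of $H^0(E(n))$ is open in a Quot scheme, on which $\det H^0(E(n'))$ is ample. So the joint frame bundle is quasi-affine.

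By Serre duality $\cH$ is the stack of pure Higgs sheaves. These are the compactly supported pure $d$-dimensional sheaves on the total space $Y$ of $K_X$, as in Simpson \cite{Simp}. So $\cH$ is open in the stack of sheaves on $\bar Y=\bP(K_X\op\cO_X)$. Choose a Hermitian metric on $K_X$, and put
\begin{equation*}
\Si(E,\phi)=\bigl\{|y|:y\in Y\text{ lies in the support of }(E,\phi)\bigr\}.
\end{equation*}
This is continuous, since the support of a pure sheaf is the support of its cycle. Assumption \ref{ass2}(a),(b) are clear. If $0\notin\Si$ then $E\cong E\ot K_X$, so (c) follows from Serre duality.

Two metrics differ by at most a constant factor $c$. An object with no $N$-gap for one has no $c^2N$-gap for the other, so $\g$ does not depend on the metric. Nor do the invariants: for $N>c^2$, the operator $a$ in \S\ref{s61} can be built from those $p_t$ with $\Si\cap[t/c,ct]=\emptyset$, and these are the same for both metrics.

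\subsection{Proof of Theorem \ref{thmA}}
\label{s52}

Write $\mu^\om=\deg_\om/r_\om$, where $r_\om,\deg_\om$ are the two top coefficients of the Hilbert polynomial, and $\tau^\om$ for Gieseker stability. Fix $\al$ and $\om$.
\smallskip

\noindent{\bf Step 1: boundedness.} Let $\om'$ vary in a compact neighbourhood of $\om$, and let $(E,\phi)$ be $\mu^{\om'}$-semistable of class $\al$. No proper step of the Harder--Narasimhan filtration of $E$ is $\phi$-invariant. So consecutive slopes differ by at most the supremum of $\mu^{\om'}(E'\ot K_X)-\mu^{\om'}(E')$ over pure $d$-dimensional $E'$, and this is uniformly bounded. Hence all the slopes are bounded. Sheaves of class $\al$ with this property form a bounded family, by \cite[Prop.s 7.19, 7.20]{Joyc2} for $d\ne2$, and by Pavel--Ross--Toma \cite[\S 3]{PRT} for $d=2$.

By Grothendieck's lemma, as in \cite[proof of Th.~7.24]{Joyc2}, their pure quotients with $\mu^{\om'}\le\mu^{\om'}(\al)$ for some such $\om'$ lie in finitely many classes. So $\Ga$ is finite and $\mu^\om$-semistability is open. Moreover, for $\om'$ close to $\om$ and classes in $\Ga$, a Higgs sheaf is $\mu^{\om'}$- or $\tau^{\om'}$-semistable if and only if it is $\mu^\om$-semistable and is not destabilized by a saturated invariant subsheaf of the same $\mu^\om$-slope. Such subsheaves have classes in $\Ga$.
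\smallskip

\noindent{\bf Step 2: refinements.} A {\it refinement\/} of $\mu^\om$ is a lexicographically ordered function
\begin{equation*}
\tau=(\mu^\om,\theta_{d-2}/r,\ldots,\theta_0/r).
\end{equation*}
Here $\theta_j:\sK\ra\R$ is linear, is zero on sheaves of dimension $<j$, and is positive on sheaves of dimension $j$. We take $r=\rk$ if $d=3$, and $r$ any convex combination of functions $r_{\om'}$ if $d=2$. For $d\le1$ the only refinement is $\mu^\om$.

We claim that for $\be\in\Ga$ the stack $\cH_\be^\sst(\tau)$ is open in $\cH_\be$ and has a separated good moduli space. Clearing denominators gives a linear map $\rho$ from $\sK$ to a lexicographically ordered space, with $\rho(\be)=0$, such that $E$ is $\tau$-semistable exactly when $\rho\le0$ on all its invariant subsheaves. As $\rho$ is positive on nonzero sheaves of dimension $<d$, it suffices to test saturated subsheaves. So the unstable locus in $\cH_\be^\sst(\mu^\om)$ is the image of finitely many relative Quot schemes, and is closed.

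By Alper--Halpern-Leistner--Heinloth \cite[Th.~A]{AHLH}, a finite type $\C$-stack with affine diagonal has a separated good moduli space if it is $\Theta$-reductive and S-complete. The stack of sheaves on $\bar Y$ has both properties \cite[\S 7]{AHLH}. In either valuative criterion, the new central fibre is the associated graded of a filtration of a $\tau$-semistable Higgs sheaf, and $\rho=0$ on each step. For $\Theta$-reductivity this holds because the steps have the classes of those of the generic filtration. For S-completeness it holds because there is an opposite filtration of another semistable object, with complementary classes. So the central fibre is $\tau$-semistable and supported in $Y$, proving the claim.
\smallskip

\noindent{\bf Step 3: moves.} Call $\tau\ra\tau'$ a {\it move\/} if $\tau'$ orders $\Ga$ in the same way as $(\tau,\nu)$, for some slope function $\nu$. Any two refinements are linked by moves and their inverses. Indeed, refinements form a convex set, so it is enough to consider small changes. A small change of $(\theta_0,r)$ is a move, as $\Ga$ is finite. For $d=3$, if $\theta_1'$ is close to $\theta_1$, then $(\theta_1',\theta_0)$ orders $\Ga$ in the same way as $(\theta_1,\theta_0+n(\theta_1'-\theta_1))$ for $n\gg0$, and the latter is a refinement.

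Let $\om'$ be close to $\om$. If $d\le1$ then $\mu^\om\ra\tau^{\om'}$ is a move. If $d\ge2$ then $\tau^{\om'}$ agrees on $\Ga$ with a refinement: take for $\theta_j$ the coefficients of the $\om'$-Hilbert polynomial, and add a large multiple of $\deg_{\om'}$ to $\theta_{d-2}$.

For a move $\tau\ra\tau'$, the function $\|\cdot\|$ is proper on all the good moduli spaces for $\tau$ if and only if it is for $\tau'$. One direction is relative GIT. For the other, $\tau$-stable objects are $\tau'$-stable, so each moduli space for $\tau$ is covered under direct sum by finitely many products of moduli spaces for $\tau'$. Properness holds for $\tau^{\om'}$ with $\om'$ rational, because Simpson's moduli spaces of sheaves on $\bar Y$ are projective \cite{Simp}. Hence for every refinement, and for $\tau^{\om'}$ with $\om'$ close to $\om$, the nonempty $\cH^\sst_\be(\tau)$ with $\be\in\Ga$ and $\tau(\be)$ fixed form a semistable family.
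\smallskip

\noindent{\bf Step 4: the invariants.} Theorem \ref{main1} now defines $[\cH_\al^\sst(\tau^\om)]_\inv$. By Theorem \ref{main2}, for $\be\in\Ga$ the element
\begin{equation}
\de_\be(\mu^\om)=\sum_{\substack{\be_1+\cdots+\be_n=\be,\ \be_i\in\Ga\\ \tau(\be_1)>\cdots>\tau(\be_n)}}\de(\cH^\sst_{\be_1}(\tau))\cdots\de(\cH^\sst_{\be_n}(\tau))
\label{mu}
\end{equation}
is unchanged by moves. Define $[\cH_\be^\sst(\mu^\om)]_\inv$ to be the degree $\be$ part of $\log(1+\sum_\ga\de_\ga(\mu^\om))$. By the Baker--Campbell--Hausdorff formula it is a Lie polynomial in the Gieseker invariants. Equation \eqref{mu} holds for $\tau=\tau^{\om'}$, and after grouping factors it holds for $\tau=\mu^{\om'}$. Part (b) follows as in Remark \ref{formal}(a). Part (a) is Theorem \ref{main1}(i), noting that if $\mu^\om$-stability and semistability agree then $\Ga\subseteq\{\al\}$.\qed

\begin{rem}
By compactness and induction on multiplicity, the invariant $[\cH_\al^\sst(\tilde\tau)]_\inv$ for any polarization is obtained from the invariants for any other by finitely many uses of \eqref{wcf}. We do not claim a single finite formula for distant polarizations; compare \cite[\S 7.8.1(D)]{Joyc2}.
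\end{rem}

\subsection{Nef anticanonical bundles, and sheaves of dimension zero}
\label{s53}

\begin{proof}[Proof of Theorem\/ {\rm\ref{thmB}(a)--(d)}]
If $d=0$ then (a) and Condition \ref{cond} are obvious, so let $-K_X$ be nef and $d>0$. For a pure $d$-dimensional sheaf $E'$, either $\mu^\om(E'\ot K_X)<\mu^\om(E')$, or $K_X$ is numerically trivial on the support of $E'$, in which case $E'\ot K_X$ and $E'$ have the same class. So $\tau(E'\ot K_X)\le\tau(E')$. Let $E_1$ be the first Harder--Narasimhan step of $E$. If $\phi:E_1\ra(E/E_1)\ot K_X$ had nonzero image $E'$, then
\begin{equation*}
\tau(E_1)\le\tau(E')\le\tau(E'\ot K_X^{-1})<\tau(E_1).
\end{equation*}
Hence $E_1$ is $\phi$-invariant, which gives (a).

A complete integral curve in $Y$ which meets the zero section lies inside it, since otherwise $K_X$ has positive degree on it. So the same holds for any connected complete subvariety. The irreducible components $Z$ of supports of objects in $\cH_\al$ have bounded number and degree. We claim that $\max_Z|y|\le c\min_Z|y|$ for a constant $c$. If not, rescale to get a sequence with $\max|y|=1$ and $\min|y|\ra0$. A limit in the Chow variety of $\bar Y$ has connected support in $Y$, which meets the zero section without lying in it, a contradiction. So Condition \ref{cond} holds.

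Now (b),(c) follow from Proposition \ref{explicit} and Theorem \ref{main1}(iii). In (d), $\cI_\al$ is empty and semistable sheaves have no Higgs fields, so Remark \ref{formal}(b) applies.
\end{proof}

\begin{ex}
Let $X$ be arbitrary and $\al$ the class of a point. Then $\cH_\al^\pl=Y$ and $\g_\al=H_2(Y,Y\sm X)=\Q\,\an{\cO_x,\phi}$. Since $\Ext^i(\cO_x,\cO_x)=\La^iT_xX$, equation \eqref{virt} gives $-[Y]\cap c_3(\La^2TX)$. Hence
\begin{equation*}
[\M_\al^\sst(\tau)]_\inv=\int_X\bigl(c_3(X)-c_1(X)c_2(X)\bigr)\cdot\an{\cO_x,\phi}.
\end{equation*}
\end{ex}

\subsection{Proof of Theorem \ref{thmC}}
\label{s54}

Start with a Halphen surface of index two, that is, a relatively minimal rational elliptic surface with one double fibre. Its only anticanonical divisor is the reduced double fibre. Let $S$ be its blow-up at a point of a smooth fibre, with exceptional curve $C_1$ and strict transform $C_2$. Then $K_S\equiv\frac12(C_1-C_2)$ and $K_S^2=-1$. We have $h^0(-K_S)=h^2(-K_S)=0$ and $\chi(-K_S)=0$, so $-K_S$ has no cohomology. There is an ample class $H$ with $H\cdot K_S>0$: subtract a multiple of $C_1$ from an ample class until its degree on $C_2$ is small and positive, and then add many fibres.

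Let $X=S\times\bP^1$ and $K=K_X$. Then
\begin{equation}
R\Hom(\cO_X,\cO_X)=\C,\quad R\Hom(\cO_X,K)=\C[-3],\quad R\Hom(K,\cO_X)=0.
\label{exts}
\end{equation}
For $\om=H+t[S]$, the number $K\cdot\om^2=2t\,K_S\cdot H-2H^2$ changes sign. As $\om\mapsto\om^2$ is a local diffeomorphism, we can choose a real ample $\om$ such that the divisor classes orthogonal to $\om^2$ are exactly $\Z K$. By the Hodge index theorem $K^2\cdot\om<0$.

Put $\al=[\cO_X]+[K]$. Suppose $\al$ is the sum of the classes of two rank one torsion-free sheaves with equal $\mu^\om$-slopes. Their determinants are $mK$ and $(1-m)K$. Comparing $\ch_2$, their cosupports have total curve class $m(m-1)K^2$. This has nonnegative $\om$-degree, so $m\in\{0,1\}$. Comparing $\ch_3$, the sheaves are then $\cO_X$ and $K$. By \eqref{exts}, the only strictly $\mu^\om$-semistable sheaf of class $\al$ is $\cO_X\op K$.

Take $\om_\pm$ close to $\om$ with $\pm K\cdot\om_\pm^2>0$. As walls are locally finite \cite[Th.~7.24]{Joyc2}, both $\M_\al^\sst(\mu^{\om_\pm})$ equal the $\mu^\om$-stable locus, so the two invariants must be equal. But the rank one invariants for $\cO_X$ and $K$ are point classes, and the wall-crossing formula says that the two invariants differ by $\pm\bigl[[\cO_X],[K]\bigr]$. By \eqref{exts} the kernel in \eqref{br1} is $\pm z^{-1}$. So this bracket is $\pm[\cO_X\op K]$, which is nonzero in $H_0(\M_\al^\pl)$.\qed
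\smallskip

In Theorem \ref{thmA} this jump is accounted for by $\cO_X\op K$ with its nonzero nilpotent Higgs field, which is stable on just one side of the wall.

\section{Proof of Theorems \ref{main1} and \ref{main2}}
\label{s6}

\subsection{Flagged objects and their invariants}
\label{s61}

Fix a semistable family $\cS$, a class $\al\in\Ga$, and a linear function $r$ positive on $\Ga$. Choose framings $F_1,\ldots,F_l$ as in Assumption \ref{ass1}(c), defined on $\cS$, with $l\ge2$. Let $\La=\coprod_k\La_k$ be a set of labels with $|\La_k|=n_k(\al)$. Say $I\subseteq\La$ has {\it class\/} $\be\in\Ga$ if $|I\cap\La_k|=n_k(\be)$ for all $k$. This determines $\be$, and forces $|I|\ge2$. We consider only subsets which have a class.

Given weights $w\in\R^\La$, put $\mu(I)=\sum_{i\in I}w_i/r(\be)$. The {\it walls\/} in $\R^\La$ are the hyperplanes $w_i=w_j$, and $\mu(I)=\mu(J)$ for disjoint $I,J$. They are pairwise distinct. Call $w$ {\it generic\/} if it lies on no wall.

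A {\it flagged object of type\/} $I$ is $E\in\cS_\be$ with a complete flag in each $F_k(E)$. We label the successive quotients $L_i$ of the flag by $i\in I\cap\La_k$, in order of decreasing weight. A subobject of $E$ inherits flags, and its type $I'\subset I$ is the set of labels at which they jump. Call the flagged object {\it semistable\/} if $\mu(I')\le\mu(I)$ for all subobjects. This is the Hilbert--Mumford condition for $\bigotimes_iL_i^{-w_i}$, twisted by powers of the $\det F_k$.

For generic $w$ equality never holds. So semistable flagged objects are indecomposable, and have finite stabilizers modulo scalars. These stabilizers are trivial, since the eigenspaces of a nonscalar automorphism of finite order would decompose the object. We obtain a separated algebraic space $P_I(w)$ on which $\|\cdot\|$ is proper. The map $\pi:P_I(w)\ra\cS_\be^\pl$ is smooth, with relative tangent bundle $T=\bigoplus_k{\rm End}(F_k)/\mathfrak b_k$, where $\mathfrak b_k$ is the stabilizer of the flag.

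\begin{dfn}
\label{cut}
A {\it cutting operator\/} on a space over $\cH_\be^\pl$ is a locally finite sum $a=\sum_j\rho_jp_{t_j}$ which is nonscalar at every point not lying over $\cU_\be^\pl$. Here each $\rho_j\ge0$ is a smooth function supported where $t_j\notin\Si$.
\end{dfn}

As the projections $p_t$ are nested, such a sum is nonscalar at a point exactly when one of its terms is. So cutting operators exist by partitions of unity, form a convex set, and can be averaged over a compact group preserving $\Si$.

A cutting operator on $P_I(w)$ gives a section of $T$, also written $a$. Where this vanishes, the eigenspaces of $a$ decompose the flagged object, so $a$ is scalar. Thus the zero set lies over $\cU_\be^\pl$, and meets $\{\|\cdot\|\le R\}$ in a compact set. We can therefore define
\begin{equation*}
\sP_I(w)=\pi_*\bigl([P_I(w)]_\virt\cap e(T;a)\bigr)\in\g_\be.
\end{equation*}
By convexity this does not depend on $a$. The left hand side of \eqref{pair} is defined in the same way. If one such moduli space is a bundle of flag varieties over another, then by the projection formula their classes differ by the Euler characteristic of the fibre.

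\subsection{Crossing a simple wall}
\label{s62}

\begin{prop}
\label{simple}
Let\/ $I,J$ be disjoint, with classes $\be,\ga$ and\/ $\be+\ga\in\Ga$. Let\/ $w$ lie on the wall\/ $\mu(I)=\mu(J)$ and on no other, and let\/ $w^<,w^>$ be nearby weights with\/ $\mu(I)<\mu(J)$ and\/ $\mu(I)>\mu(J)$. Then
\begin{equation*}
\sP_{I\amalg J}(w^<)-\sP_{I\amalg J}(w^>)=\bigl[\sP_I(w),\sP_J(w)\bigr].
\end{equation*}
\end{prop}

\begin{proof}
{\bf Step 1: the master space.} Let $\mathcal F$ be the rigidified stack of $w$-semistable flagged objects of type $I\amalg J$. Subobjects of equal slope have type $I$ or $J$. The decomposable objects are the sums $E_I\op E_J$ with $E_I\in P_I(w)$ and $E_J\in P_J(w)$. Pick $i\in I$ and $j\in J$, and put $L=L_i\ot L_j^{-1}$. Write points of $\bP(\cO\op L)\ra\mathcal F$ as $(E,\ell)$ with $\ell\in L\cup\{\infty\}$. Let $W$ be the complement of
\begin{equation*}
\{\ell=0,\ E\text{ has a subobject of type }J\}\cup\{\ell=\infty,\ E\text{ has one of type }I\}.
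\end{equation*}
This is the semistable locus for the relative polarization symmetric in $0$ and $\infty$, as in \cite{Thad}. It has no strictly semistable points, and its stabilizers are trivial, because scaling $E_I$ acts on $L$ with weight one. So $W$ is a separated algebraic space on which $\|\cdot\|$ is proper.

Let $t\in S^1$ act by $\ell\mapsto t^{-1}\ell$. The action is free away from the fixed locus, which has three parts. These are $P_{I\amalg J}(w^<)$ at $\ell=0$, with normal weight $-1$; $P_{I\amalg J}(w^>)$ at $\ell=\infty$, with normal weight $1$; and $P_I(w)\times P_J(w)$. On the last we trivialize $L_i$ and $L_j$, and then $S^1$ acts on $E_I,E_J$ with weights $1,0$. Choose an invariant cutting operator $a$ on $W$.
\smallskip

\noindent{\bf Step 2: a smooth chart.} Take a chart for $\bM_{\be+\ga}^\pl$ from Proposition \ref{chart}. Then $W=\hat W/G$, where $\hat W\subseteq\hat R\times Q$ is open, and $Q$ is a $\bP^1$-bundle over a product of flag varieties. Invariant Hermitian metrics on the bundles $F_k\ot L_j^{-1}$ over $W$ give a smooth equivariant map $m:\hat W\ra G/G_c\cong\Lie G/\Lie G_c$, with $m^{-1}(0)/G_c=W$. Extend $m$ and the section $a$ smoothly and $G_c\times S^1$-equivariantly to a neighbourhood of $\hat W$ in $\hat V\times Q$. Choose the neighbourhood to meet $\hat R\times Q$ in $\hat W$, and so that $G_c$ acts freely on it. Let $A$ be its quotient by $G_c$, and set
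\begin{equation*}
O=V_1\op(\Lie G/\Lie G_c)\op T,\qquad \sfs=(s+\bar\si,\,m,\,a).
\end{equation*}
Orient $TA-O$ by the complex structures, conjugated on the fibres of $\hat V$. We use the notation of \S\ref{s24}.

The zero set $B$ is the locus in $W$ where $a$ preserves the flags. At a point of $B$ either $a$ is scalar, or the point lies in $P_I(w)\times P_J(w)$ and $a$ acts on $E_I,E_J$ by distinct real scalars $c_I,c_J$. Let $U$ be the locus of the second kind. At its points $E_I,E_J$ are separated. Also $B\sm U$ is closed in $W$ and lies over $\cU^\pl_{\be+\ga}$. So any $\eta\in H^*(\cU_{\be+\ga}^\pl,\cU_{\be+\ga}^{\prime\pl})$ pulls back to a compactly supported equivariant class on $B\sm U$.

Along $P_I(w)\times P_J(w)$, the fixed part of the chart resolves the weight zero part of $\bT_\bM$, and its cone is the normal cone in the fixed part of $V$, as in Graber--Pandharipande \cite{GrPa}. By Assumption \ref{ass1}(a) this is the product obstruction theory. The fixed part of $T$ is $T_I\op T_J$, the sum of the bundles for the two factors. So by Lemma \ref{lemvirt} and the proof of Proposition \ref{chart}(c), on this part of $Z$ we have
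\begin{equation}
[Z]=(-1)^{\chi(\be,\ga)}\bigl([P_I(w)]_\virt\bt[P_J(w)]_\virt\bigr)\cap e(T_I\op T_J;a).
\label{fixed}
\end{equation}
The sign appears because \S\ref{s24} conjugates the negative weight part of $TA-O$, whose class is $-\cE_{\be,\ga}^\vee$. In the same way, $P_{I\amalg J}(w^<)$ and $P_{I\amalg J}(w^>)$ appear with signs $-1$ and $1$.
\smallskip

\noindent{\bf Step 3: the normal derivative.} Work on $Z\cap(P_I(w)\times P_J(w))$, where $a$ acts by scalars $c_I,c_J$. Consider the complex of real $S^1$-bundles
\begin{equation}
(\Lie G)^\mov\longrightarrow(V_0\op E_2^*\op T)^\mov\longrightarrow(V_1\op T)^\mov,
\label{three}
\end{equation}
given by the moving parts of the action of $G$ and of the derivative of $(s+\bar\si,a)$. The normal derivative of $\sfs$ is obtained from \eqref{three} by cancelling the first term against the $G_c$-orbits and the equation $m=0$.

There is a subcomplex $T^\mov\ra T^\mov$, the derivative of $a$ in the flag directions. It is multiplication by $\pm(c_I-c_J)$ on each of the two weight spaces, so it is exact on $U$. Its class in $K(Z,U)$ is zero, because adding an imaginary constant makes it invertible everywhere.

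The quotient complex has second differential ${\rm d}s+\overline{{\rm d}\si}$. If a complex $S^1$-bundle has weight spaces $V^k$, its $k^{\rm th}$ part in the sense of \S\ref{s24} is $V^k\op\overline{V^{-k}}\cong V^k\op(V^{-k})^*$. With this identification, the $k^{\rm th}$ part of the quotient complex is made of the first two differentials in the weight $k$ part of \eqref{five}, and the adjoints of the last two. So the two complexes give the same operator $\partial+\partial^*$ between their even and odd parts. The weight $k$ part of \eqref{five} is exact for $k\ge2$, and is $\Th_{\be,\ga}[1]$ for $k=1$. By Lemma \ref{theta} we conclude that $D_k$ is invertible for $k\ge2$, that $D_1$ is invertible on $U$, and that $D_1$ and $\Th_{\be,\ga}$ have the same class in $K(Z,U)$.
\smallskip

\noindent{\bf Step 4: the residue.} Proposition \ref{residue} and \eqref{fixed} now show that the value of $\eta$ on $\sP_{I\amalg J}(w^<)-\sP_{I\amalg J}(w^>)$ is
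\begin{equation}
(-1)^{\chi(\be,\ga)}\Res_z\int_{[P_I(w)]_\virt\bt[P_J(w)]_\virt}\bar e_z(\Th_{\be,\ga})\,e(T_I\op T_J;a)\,\eta_z,
\label{res}
\end{equation}
where $\eta_z$ is the pullback of $\eta$ by $\Phi\circ(\Psi\times{\rm id})$. By \eqref{br1}, the value of $\eta$ on $[\sP_I(w),\sP_J(w)]$ is \eqref{res} with $a$ replaced by $(a_I,a_J)$, for cutting operators $a_I,a_J$ on the two factors.

The class $\bar e_z(\Th_{\be,\ga})$ is supported on the closed set of nonseparated pairs. So it is enough to show that on this set, the zeros of $(1-u)a+u(a_I,a_J)$ for $u\in[0,1]$ all lie over $\cU_{\be+\ga}$. Suppose $E_I,E_J$ are not separated and $E_I\op E_J$ has an $N$-gap. Then one of $E_I,E_J$ has an $N$-gap, so $a_I$ or $a_J$ is nonscalar. Also some term of $a$ is nonscalar on $E_I\op E_J$, and hence on one of the summands, as they are not separated. So for every $u$ the combination is nonscalar on $E_I$ or on $E_J$, and the section does not vanish.
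\end{proof}

\subsection{Completing the proof}
\label{s63}

For generic $w$ and $I$ of class $\be$, define elements of $U(\g)$ by
\begin{equation*}
\De_I=\sum_{\substack{I=I_1\amalg\cdots\amalg I_n\\ \mu(I_1)>\cdots>\mu(I_n)}}\sP_{I_1}(w)\cdots\sP_{I_n}(w),\qquad \de_\be=\frac{\De_I}{\prod_kn_k(\be)!},
\end{equation*}
with $\De_\emptyset=\de_0=1$. By Definition \ref{deffam}(i), any union of blocks $I_j$ has a class.
\smallskip

\noindent{\bf Independence of choices.} Crossing a wall $w_i=w_j$ only exchanges two labels in the flags, and changes no term. On crossing $\mu(I')=\mu(I'')$, only $\sP_{I'\amalg I''}$ jumps, and the only change of order is that adjacent factors $\sP_{I'},\sP_{I''}$ are exchanged. These two effects cancel by Proposition \ref{simple}. So $\De_I$ is independent of $w$, and $\de_\be$ is independent of $I$. If the weights are positive with very large ratios, disjoint subsets are ordered by their largest weights, whatever $r$ is. So $\de_\be$ is independent of $r$.

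Add a further framing $F$, and give its labels very small weights. This replaces each $P_I(w)$ by a full flag bundle over it, and multiplies $\De_I$ by $n_F(\be)!$. So $\de_\be$ is independent of the framings. Finally, only the $\cS_\be$ with $\al-\be\in\Ga\cup\{0\}$ enter $\de_\al$, and they consist of the summands of objects of $\cS_\al$. So $\de_\al$ depends only on $\cS_\al$.
\smallskip

\noindent{\bf Definition of the invariants.} Each $\sP_I(w)$ is primitive in $U(\g)$. So the coproduct of $\De_I$ is $\sum_{I=I'\amalg I''}\De_{I'}\ot\De_{I''}$, and that of $\de_\al$ is $\sum_{\be+\ga=\al}\de_\be\ot\de_\ga$. Thus $\de=1+\sum_\be\de_\be$ is group-like, and $\epsilon=\log\de$ is primitive, in all degrees in $\Ga$. Define $[\cS_\al]_\inv\in\g_\al$ to be the degree $\al$ part of $\epsilon$. Then $\de(\cS_\al)=\de_\al$, and the invariants lie in the Lie subalgebra generated by the $\sP_I(w)$.
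\smallskip

\noindent{\bf Theorem \ref{main1}(i).} There are no subobjects, so $\De_\La=\sP_\La(w)$, and $P_\La(w)$ is the whole flag bundle over the algebraic space $\cS_\al^\pl$.
\smallskip

\noindent{\bf Theorem \ref{main1}(ii).} We may suppose $F=F_1$. Give one label $i\in\La_1$ weight $1$, and the rest very small weights. If $i\in I$ then $P_I(w)$ is a flag bundle over $J_\be$, and $I$ comes first in any partition containing it. Writing $\Upsilon_\be$ for the left hand side of \eqref{pair} in class $\be$, we obtain
\begin{equation*}
n_F(\al)\,\de_\al=\sum_\be\Upsilon_\be\,\de_{\al-\be}.
\end{equation*}
Let $\partial$ be the derivation which multiplies degree $\be$ by $n_F(\be)$. In degrees in $\Ga$ we get
\begin{equation*}
\sum_\be\Upsilon_\be=(\partial e^\epsilon)e^{-\epsilon}=\sum_{n\ge1}\frac1{n!}({\rm ad}\,\epsilon)^{n-1}(\partial\epsilon),
\end{equation*}
which is \eqref{pair}. Uniqueness follows by induction on $n_F(\al)>0$.
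\smallskip

\noindent{\bf Theorem \ref{main1}(iii).} We show that $\sP_I(w)\in\g^0$. This is clear if $\cI_\be=\emptyset$. Otherwise $\chi(\be,\be)=0$, and $\sP_I(w)$ comes from a class $c\in H_2(P,P^\times)$, where $P=P_I(w)$ and $P^\times$ is the part over $\cI_\be^\pl$. Let $S^1$ rotate the Higgs field. It acts on $P^\times$ with finite stabilizers, by Assumption \ref{ass2}(a).

Suppose $\zeta\in H^1(P^\times)$ vanishes on all orbits. By the Gysin sequence it lifts to $H^1_{S^1}(P^\times)$, and $H^*_{S^1}(P^\times)$ is a torsion $\Q[z]$-module. By Lemma \ref{lemvirt}, and taking $a$ invariant, pairing with $\partial c$ lifts to a $\Q[z]$-linear map $H^*_{S^1}(P^\times)\ra\Q[z]$. This map must be zero, so $\zeta(\partial c)=0$. Hence $\partial c$ is a combination of orbits. Subtracting the corresponding disc classes from $\sP_I(w)$ leaves a class from $H_2(\cH_\be^\pl)=H_2(\M_\be^\pl)$.
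\smallskip

\noindent{\bf Theorem \ref{main2}.} Let $\nu=\theta/r$, and write $\theta=\sum_kc_kn_k$. Take $w_i=c_k+\varepsilon w'_i$ for $i\in\La_k$, with $w'$ generic and $\varepsilon>0$ small. A flagged object is $w$-semistable exactly when it lies over $\cS(\nu)$ and is $w'$-semistable in that family. The blocks of a partition are ordered first by $\nu$, and then by $w'$. Collecting the blocks of equal $\nu$-slope in $\De_\La$ gives \eqref{hn}.\qed

\section{Proof of Theorem \ref{thmB}(e)}
\label{s7}

Fix $K_X\cong\cO_X$. Taking $\phi={\rm id}$ gives a section of $\cI_\be\ra\M_\be$, so classes from $\M_\be^\pl$ vanish in $\g_\be$, and $\g^0$ is spanned by discs. There is a linear map $\deg:\g^0_\be\ra\Q$ sending each disc to $1$. It is the winding number of the determinant of $\phi$ on $R\Gamma(E(n))$ along the boundary, divided by $\chi(E(n))$ for $n\gg0$.

Let $\cS$ be the family of $\tau$-semistable Higgs sheaves which are summands of those of class $\al$, and let $F(E)=H^0(E(n))$ for $n\gg0$. On $\sK\op\Z$ define the antisymmetric form
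\begin{equation*}
\bar\chi\bigl((\be,b),(\ga,c)\bigr)=\chi(\be,\ga)+c\,n_F(\be)-b\,n_F(\ga).
\end{equation*}
Let $\mathfrak l$ be the Lie algebra with basis $\lambda^x$, $x\in\sK\op\Z$, and $[\lambda^x,\lambda^y]=(-1)^{\bar\chi(x,y)}\bar\chi(x,y)\lambda^{x+y}$. By \eqref{br3}, the maps $u\mapsto\deg(u)\lambda^{(\be,0)}$ give a Lie algebra morphism $\g^0\ra\mathfrak l$. Let $\bar\epsilon$ be the image of $\sum_\be[\cS_\be]_\inv$.

Let $PI_\be$ be the virtual count of Joyce--Song stable pairs $\cO_X(-n)\ra E$ of class $\be$, with $PI_0=1$. By \cite[Th.~5.27]{JoSo}, the identity
\begin{equation}
\sum_\be PI_\be\,\lambda^{(\be,1)}=\exp({\rm ad}\,\bar\epsilon)\,\lambda^{(0,1)}
\label{js}
\end{equation}
holds in degrees $\be\in\Ga$ when $\bar\epsilon$ is replaced by $-\sum_\be\overline{DT}{}^\be(\tau)\lambda^{(\be,0)}$. As \eqref{js} determines $\bar\epsilon$ inductively, it is enough to prove it for our $\bar\epsilon$.
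\smallskip

\noindent{\bf Step 1: adding pairs.} Enlarge $\cS$ by {\it pairs\/} $(E,\phi,L_0,v)$ of class $(\be,1)$, where $(E,\phi)\in\cS_\be$ or $E=0$, $L_0$ is a line, and $v:L_0\ra F(E)$. Their stack is the vector bundle $T'=F\ot L_0^{-1}$ over $\cS_\be\times[*/\bG_m]$. It has the same good moduli space as $\cS_\be$, and we pull the virtual class back to it. Add a label $0$ for $L_0$, and put $r(\be,1)=r(\be)+1$. The spaces $P_I(w)$ and $W$ of \S\ref{s6} are defined as before.

Give a pair the spectrum $\Si(E,\phi)\cup\{0\}$, and let $p_t$ be zero on $L_0$. Where the section $\phi v$ of $T'$ vanishes, the $p_t$ are endomorphisms of the pair. So for $0\in I$, the section $(a,\phi v)$ of $T\op T'$ vanishes only at pairs with no $N$-gap. These have $\|E\|$ bounded, by Condition \ref{cond}. Hence the zero set is compact, and we can define
\begin{equation*}
\sP_I(w)=(-1)^{n_F(\be)}\int_{[P_I(w)]_\virt}e(T\op T';a,\phi v)\cdot\lambda^{(\be,1)}\in\mathfrak l.
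\end{equation*}

Proposition \ref{simple} holds in $\mathfrak l$ for $0\in J$. To see this, add the coordinates $v$ to $Q$ in Step 2 of its proof, add $(T',\phi v)$ to $(O,\sfs)$, and take $\eta=1$. In Step 3 the complex \eqref{three} gains the subcomplex $\phi:F(E_I)\ra F(E_I)$. This has weight one, and is exact at separated points, where $0\notin\Si(E_I)$. So it is added to $\Th_{\be,\ga}$ in \eqref{res}, and Step 4 is unchanged. Now $\sP_I(w)$ is a combination of discs, and the cycle for $J$ is a 0-cycle which can be moved to $\phi=0$. On a disc times a point, the new complex has $c_1=(\chi(\be,\ga)+n_F(\be))\zeta$, as in the proof of \eqref{br2}. With the signs $(-1)^{n_F}$, this gives the bracket of $\mathfrak l$.

As in \S\ref{s63}, it follows that $\De_{\La\cup\{0\}}\in U(\mathfrak l)$ is independent of $w$. If $w_0\ll0$, the only semistable pair has $E=0$, and its block comes last. If $w_0\gg0$, the block containing $0$ comes first, and $P_I(w)$ is a flag bundle over the space $J_\be$ of Theorem \ref{main1}(ii). Therefore $\bigl(\sum_\be PI'_\be\lambda^{(\be,1)}\bigr)e^{\bar\epsilon}=e^{\bar\epsilon}\lambda^{(0,1)}$, where $PI'_0=1$ and
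\begin{equation*}
PI'_\be=(-1)^{n_F(\be)}\int_{[J_\be]_\virt}e(T';\phi v)=\int_{[J_\be]_\virt}e\bigl(T^{\prime*};\overline{\phi v}\bigr).
\end{equation*}
This is \eqref{js} with $PI'_\be$ in place of $PI_\be$.
\smallskip

\noindent{\bf Step 2: $PI'_\be=PI_\be$.} On $J_\be$, if $\phi v=0$ then $\phi=0$, since otherwise $\ker\phi$ is a subobject containing $v$. So the zero set is the projective scheme $J^0_\be$ of Joyce--Song pairs. Pull back $E_\bullet$ and $C$ from Definition \ref{defvirt} to $J^0_\be$. The map $\phi\mapsto\phi v$ is dual to a surjection $T^{\prime*}\ra\mathop{\rm Coker}q$, which we lift continuously to $E_2$. The kernel $E'$ of $E_1\op T^{\prime*}\ra E_2$ is a topological vector bundle containing $C$. The map $\xi\mapsto(\overline{\xi\circ q},\overline{\phi v})$ takes $E_2^*$ antilinearly onto the orthogonal complement of $E'$. So \eqref{virt} gives
\begin{equation*}
PI'_\be=\int_{[C]}e(E';c)=\int c(E')\cap s(C)=\int c\bigl(\bT_\bM+T'-T^{\prime*}\bigr)^{-1}\cap c_F(J_\be^0),
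\end{equation*}
where $s(C)$ is the Segre class and $c_F$ is Fulton's canonical class. Up to trivial bundles, $\bT_\bM+T'-T^{\prime*}$ is the class of $R\Hom(\mathbb I,\mathbb I)[1]$ for $\mathbb I=[\cO_X(-n)\ra E]$, and so of the virtual tangent bundle in \cite[\S 12]{JoSo}. By Siebert's formula \cite[Th.~4.6]{Sieb}, the right hand side is the degree $PI_\be$ of the virtual class. This proves \eqref{js}, and Theorem \ref{thmB}(e).\qed

\begin{thebibliography}{99}

\bibitem{AHR} J. Alper, J. Hall and D. Rydh, {\it A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020), 675--738.

\bibitem{AHLH} J. Alper, D. Halpern-Leistner and J. Heinloth, {\it Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023), 949--1038.

\bibitem{AnJo} R. Anderson and D. Joyce, {\it The Pandharipande--Thomas rationality conjecture for superpositive curve classes on projective complex $3$-manifolds}, arXiv:2604.05664, 2026.

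\bibitem{ArPs} D. Aranha and P. Pstr\c{a}gowski, {\it The intrinsic normal cone for Artin stacks}, Ann. Inst. Fourier 74 (2024).

\bibitem{BeFa} K. Behrend and B. Fantechi, {\it The intrinsic normal cone}, Invent. Math. 128 (1997), 45--88.

\bibitem{Bojk} A. Bojko, {\it Wall-crossing for Calabi--Yau fourfolds: framework, tools, and applications}, arXiv:2507.05922, 2025.

\bibitem{BKLT} A. Bojko, N. Kuhn, H. Liu and F. Thimm, {\it Wall-crossing for equivariant DT4 invariants}, arXiv:2608.23515, 2026.

\bibitem{BoJo} D. Borisov and D. Joyce, {\it Virtual fundamental classes for moduli spaces of sheaves on Calabi--Yau four-folds}, Geom. Topol. 21 (2017), 3231--3311.

\bibitem{GrPa} T. Graber and R. Pandharipande, {\it Localization of virtual classes}, Invent. Math. 135 (1999), 487--518.

\bibitem{GHH} M.G. Gulbrandsen, L.H. Halle and K. Hulek, {\it A relative Hilbert--Mumford criterion}, Manuscripta Math. 148 (2015), 283--301.

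\bibitem{Joyc1} D. Joyce, {\it Configurations in abelian categories. IV. Invariants and changing stability conditions}, Adv. Math. 217 (2008), 125--204.

\bibitem{Joyc2} D. Joyce, {\it Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694, 2021.

\bibitem{JoSo} D. Joyce and Y. Song, {\it A theory of generalized Donaldson--Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012), no.~1020.

\bibitem{Kalk} J. Kalkman, {\it Cohomology rings of symplectic quotients}, J. Reine Angew. Math. 458 (1995), 37--52.

\bibitem{KaMo} I. Karpov and M. Moreira, {\it Generalized K-theoretic invariants and wall-crossing via non-abelian localization}, arXiv:2512.22360, 2025.

\bibitem{KiLi} Y.-H. Kiem and J. Li, {\it Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013), 1025--1050.

\bibitem{KoSo} M. Kontsevich and Y. Soibelman, {\it Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, arXiv:0811.2435, 2008.

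\bibitem{KLT} N. Kuhn, H. Liu and F. Thimm, {\it Wall-crossing for invariants of equivariant 3CY categories}, arXiv:2512.23012, 2025.

\bibitem{Moch} T. Mochizuki, {\it Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009.

\bibitem{OhTh} J. Oh and R.P. Thomas, {\it Counting sheaves on Calabi--Yau $4$-folds, I}, Duke Math. J. 172 (2023), 1333--1409.

\bibitem{PRT} M. Pavel, J. Ross and M. Toma, {\it Uniform boundedness of semistable pure sheaves on projective manifolds}, arXiv:2403.12855, 2024.

\bibitem{Sieb} B. Siebert, {\it Virtual fundamental classes, global normal cones and Fulton's canonical classes}, pages 341--358 in {\it Frobenius manifolds}, Aspects Math. E36, Vieweg, 2004.

\bibitem{Simp} C. Simpson, {\it Moduli of representations of the fundamental group of a smooth projective variety I, II}, Publ. Math. IH\'ES 79 (1994), 47--129, and 80 (1994), 5--79.

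\bibitem{Thad} M. Thaddeus, {\it Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996), 691--723.

\end{thebibliography}

\end{document}
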